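\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\hh}{\widehat h}
\newcommand{\hL}{\widehat L}
\newcommand{\lat}[1]{\langle #1\rangle}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Non-existence of strongly regular graphs]{Non-existence of strongly regular graphs via integral lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a congruence for the eigenvalue multiplicities of a strongly regular graph. It excludes infinite families of parameters, one of which begins with $(76,30,8,14)$. Using shadows of unimodular lattices, we also exclude eleven parameter sets with smallest eigenvalue $-3$, including the smallest open case $(69,20,7,5)$. No computer is used.
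\end{abstract}

\maketitle

\section{Introduction}

A graph $G$ on $v$ vertices is \emph{strongly regular} (SRG) with parameters $(v,k,\lambda,\mu)$ if it has valency $k$ and two distinct vertices have $\lambda$ or $\mu$ common neighbors according as they are adjacent or not. Apart from $k$, it has two eigenvalues $r>s$. The existence problem is open for many parameters, see \cite{Br,BvM}. Bondarenko, Prymak and Radchenko \cite{BPR} settled it in the negative for $(76,30,8,14)$ by a geometric argument ending in a computer search. Our first theorem shows that their result is an instance of a general arithmetic obstruction.

\begin{theorem}\label{congruence}
Let $G$ be an SRG on $v$ vertices with integer eigenvalues $r>s$, and suppose that $-1$ is a square modulo $r-s$. Let $n$ be the multiplicity of $r$ or of $s$, and write $(r-s)n/v=a/b$ in lowest terms. Then, modulo $4$,
\[
n\equiv\begin{cases} b-1,&\text{if $a$ is even},\\ a,&\text{if $b$ is even},\\ b-1+v/2,&\text{if $ab$ is odd (in which case $v$ is even)}.\end{cases}
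\]
\end{theorem}

\begin{corollary}\label{families}
There is no SRG with any of the following parameters:
\begin{itemize}
\item[(i)] $\bigl(3p^2+1,\frac{3p(p-1)}2,\frac{(p-3)(3p+1)}4,\frac{(p-1)(3p-1)}4\bigr)$, where $p\equiv5\pmod 8$ is prime;
\item[(ii)] $(q^2,t(q+1),t^2+3t-q,t(t+1))$, where $t$ is odd and every prime factor of $q$ is $1$ modulo $4$;
\item[(iii)] $(96,35,10,14)$, $(105,40,15,15)$, $(112,36,10,12)$, $(120,34,8,10)$, $(120,35,10,10)$, $(133,32,6,8)$, $(176,25,0,4)$.
\end{itemize}
\end{corollary}

The case $p=5$ of (i) is the theorem of \cite{BPR}. Theorem~\ref{congruence} also recovers the computer-assisted exclusion of $(75,32,10,16)$ in \cite{AM}. To our knowledge, all the sets in (iii) were open, as were $(169,42,5,12)$ and $(169,70,27,30)$ from (ii).

The complement of a $(76,30,8,14)$ SRG would have smallest eigenvalue $-3$. Our second theorem concerns this class of graphs.

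\begin{theorem}\label{main}
There is no SRG with any of the parameters
\begin{gather*}
(69,20,7,5),\ (99,42,21,15),\ (105,52,29,22),\ (154,81,48,36),\\
(162,69,36,24),\ (196,81,42,27),\ (225,96,51,33),\ (232,77,36,20),\\
(261,84,39,21),\ (288,105,52,30),\ (300,117,60,36).
\end{gather*}
\end{theorem}

Koolen and Gebremichel \cite[Table~1]{KG} reduced the existence of primitive SRGs with $s=-3$, $v>276$ and $\mu\notin\{6,9\}$ to twelve parameter sets, and conjectured that there are no such graphs. Ten of the sets were recently excluded by computer-assisted semidefinite programming \cite{LY,LWYC}. The other two are the last two in Theorem~\ref{main}. Together these results prove the conjecture.

\begin{corollary}
A primitive SRG with smallest eigenvalue $-3$ has $\mu\in\{6,9\}$ or at most $276$ vertices.
\end{corollary}

We fall one case short of deciding all parameters with $s=-3$ and $\mu\notin\{6,9\}$. After Theorem~\ref{main} and the exclusion of $(85,14,3,2)$ in \cite{SZ}, the only such set that we know to be undecided is $(189,60,27,15)$; see Remark~\ref{r189}.

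Both proofs use the lattice generated by a Euclidean representation of $G$. For Theorem~\ref{congruence} we evaluate its Gauss sum in two ways. For Theorem~\ref{main} we embed it in a unimodular lattice. The graph restricts the short vectors of this lattice and of its shadow, and theta series show that the restrictions cannot all hold.

Several of the ideas have predecessors. Maximal overlattices were applied to tight spherical designs in \cite{BMV,NV}, and parity arguments of a similar kind to quasi-symmetric designs in \cite{Ca}. A signature congruence of Martinet is applied to Seidel matrices in \cite{Eq}; this is the nearest relative of Theorem~\ref{congruence} that we know. Akiyama \cite{Ak} excluded $(266,45,0,9)$ by gluing to an even unimodular lattice and using harmonic theta series. The lattices of ranks $25$ to $27$ that occur below were studied by Borcherds \cite{Bo}, and the rank estimate for unions of cycles adapts one from \cite{BPR}.

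Section~\ref{prel} collects the facts we need about lattices, and Section~\ref{sect-cong} proves Theorem~\ref{congruence} and Corollary~\ref{families}. Section~\ref{sect-red} reduces Theorem~\ref{main} to questions about unimodular lattices, which are answered in Sections~\ref{s105}--\ref{s69}.

\section{Preliminaries}\label{prel}

\subsection{Spectral properties}
Let $V$ be the vertex set and $A$ the adjacency matrix of $G$. Then $(A-rI)(A-sI)=\mu J$, where $J$ is the all-ones matrix. We put $m=r-s$ and denote by $f$ the multiplicity of $r$.

\subsection{Lattices and shadows}
Lattices are positive definite and, except for duals, integral. The \emph{norm} of $x$ is $|x|^2$, and a \emph{root} is a lattice vector of norm $2$. We write $\lat a$ for the rank one lattice of determinant $a$, and $[a,b,c]$ for the lattice with Gram matrix $\left(\begin{smallmatrix}a&b\\b&c\end{smallmatrix}\right)$. The \emph{discriminant form} of $M$ is the inner product modulo $1$ on $M^*/M$. Two lattices with opposite discriminant forms glue to a unimodular lattice in which each is the orthogonal complement of the other. Conversely, such complements have opposite forms.

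A vector $\xi\in M$ is \emph{characteristic} if $\xi\cdot x\equiv|x|^2\pmod2$ for all $x\in M$. Let $\Lambda$ be odd unimodular of rank $n$. The halves of its characteristic vectors form a coset $S$ of $\Lambda$, the \emph{shadow}, and their norms are $n/4$ modulo $2$. Let $R$ be the set of roots, $N=|R|$, and $\Lambda_3$ the set of vectors of norm $3$. Let $S_0$ and $S_1$ consist of the shadow vectors of norm $(n-24)/4$ and $(n-16)/4$. Put
\[
\gamma(n)=4(n^2-69n+1208),\qquad c=\tfrac12(n-16)(n-23)+\tfrac14N.
\]

\begin{proposition}\label{moments}
Let $22\le n\le33$. Suppose that $\Lambda$ has no vector of norm $1$ and $S$ has no vector of norm at most $1/4$. For any quadratic form $Q$ with trace $\tau$,
\begin{equation}\label{norm3}
\sum_{\Lambda_3}Q=(\gamma(n)+2N)\tau+2(n-36)\sum_RQ+2^{35-n}\sum_{S_0}\Bigl(Q-\frac\tau4\Bigr).
\end{equation}
If $S_0$ is empty, then
\begin{equation}\label{shadow}
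|S_1|=2^{n-24}\bigl(N+2n(n-23)\bigr),\qquad \sum_{S_1}Q=2^{n-24}\Bigl(c\tau-2\sum_RQ\Bigr).
\end{equation}
\end{proposition}

\begin{proof}
Let $\theta_2,\theta_3,\theta_4$ be the Jacobi theta series, with $\theta_3=\sum q^{t^2}$. Put $\Delta=\theta_2^4\theta_4^4/16=q-8q^2+28q^3-\cdots$ and $\Phi=\theta_4^4-\theta_2^4=1-24q+\cdots$. The polynomial $P=Q-\tau|x|^2/n$ is harmonic. By Hecke's theorem (see \cite{CS2,Pa}),
\[
\sum_{\Lambda}q^{|x|^2}=\sum_{0\le i\le n/8}a_i\theta_3^{n-8i}\Delta^i,\qquad
\sum_{\Lambda}P(x)q^{|x|^2}=\Phi\sum_{0\le i\le n/8}b_i\theta_3^{n-8i}\Delta^i.
\]
By Poisson summation, the corresponding sums over $S$ are obtained on replacing $\theta_3,\Delta,\Phi$ by $\theta_2$, $-\theta_3^4\theta_4^4/16$, $-(\theta_3^4+\theta_4^4)$. Their $i$-th terms begin with $(-1)^i2^{n-12i}q^{(n-8i)/4}$ times $a_i$ and $-2b_i$, respectively. Hence $a_4=b_4=0$, $|S_0|=-2^{n-36}a_3$ and $\sum_{S_0}P=2^{n-35}b_3$. If $S_0$ is empty, then also $|S_1|=2^{n-24}a_2$ and $\sum_{S_1}P=-2^{n-23}b_2$.

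Comparing coefficients up to $q^3$ gives $a_0=1$, $a_1=-2n$, $b_0=b_1=0$, $a_2=N+2n(n-23)$, $b_2=\sum_RP$, and
\[
|\Lambda_3|=\tfrac n3\gamma(n)+2(n-24)N+a_3,\qquad \sum_{\Lambda_3}P=2(n-36)b_2+b_3.
\]
It remains to substitute $Q=P+\tau|x|^2/n$.
\end{proof}

\subsection{Lattices of rank $27$}
\begin{lemma}\label{rank27}
Let $\Lambda$ be unimodular of rank $27$, and let $\xi\in\Lambda$ have norm $3$.

(a) The sublattice $\Lambda^+=\{x\in\Lambda:|x|^2\equiv x\cdot\xi\pmod 2\}$ lies in a unimodular lattice of rank $27$ in which $\xi$ is characteristic.

(b) Suppose that $\xi$ is characteristic and $\Lambda$ has no vector of norm $1$. Let $\cP=\{z\in\Lambda_3:z\cdot\xi=1\}$, and call its elements \emph{points}. Then for every $x\in\Lambda\otimes\R$,
\begin{equation}\label{points}
\begin{gathered}
\sum_{z\in\cP}z\cdot x=(273+N)\,\xi\cdot x,\\
\sum_{z\in\cP}(z\cdot x)^2=(84+N)|x|^2+63(\xi\cdot x)^2-9\sum_{\alpha\in R}(\alpha\cdot x)^2.
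\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
(a) Assume $\Lambda^+\ne\Lambda$. Choose $\sigma\in S$ with $\sigma\cdot\xi=3/2$, and put $t=\sigma-\xi/2$. Then $t\perp\xi$, the norm of $t$ is even, $2t\in\Lambda^+$, and $t$ has integer products with $\Lambda^+$ but not with $\Lambda$. The lattice $\Lambda^++\Z t$ is as required.

(b) As there are no vectors of norm $1$, we have $S_0=\{\pm\xi/2\}$, all roots are orthogonal to $\xi$, and $\Lambda_3=\pm\cP\cup\{\pm\xi\}$. So \eqref{norm3} reads $\sum_\cP Q=(84+N)\tau+63Q(\xi)-9\sum_RQ$. Take $Q(z)=(z\cdot\xi)(z\cdot x)$ and $Q(z)=(z\cdot x)^2$.
\end{proof}

\section{A congruence for the multiplicities}\label{sect-cong}

\begin{proof}[Proof of Theorem~\ref{congruence}]
Let $\Pi$ be the orthogonal projector onto the eigenspace of dimension $n$, and let $x_i$, $i\in V$, be the columns of $\sqrt m\,\Pi$. Then
\[
|x_i|^2=\frac ab,\qquad \sum_ix_i=0,\qquad \sum_i(w\cdot x_i)x_i=mw
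\]
for all $w$ in the eigenspace. The Gram matrix $m\Pi$ differs from $A-sI$ or $rI-A$ by a multiple of $J$. Hence the differences $x_i-x_l$ generate an even lattice $\Gamma$ of rank $n$, and $x_i\in\Gamma^*$. Fix one vector $x=x_i$. For $w\in\Gamma^*$ all the numbers $w\cdot x_l$ are congruent to $w\cdot x$ modulo $1$.

The function $e(w)=\exp(\pi\ii|w|^2)$ is well defined on $\Gamma^*/\Gamma$. By Milgram's formula \cite[Appendix~4]{MH}, its sum $T$ equals $|\Gamma^*/\Gamma|^{1/2}\exp(\pi\ii n/4)$. So $T^2$ is a positive multiple of $\ii^n$.

For $\epsilon\in\{0,\frac12\}$, let $H_\epsilon$ be the set of classes with $w\cdot x\equiv\epsilon\pmod1$, and $T_\epsilon=\sum_{H_\epsilon}e(w)$. On $H_0$ the integers $w\cdot x_l$ have sum zero, so $mw\in\Gamma$ and $m|w|^2=\sum_l(w\cdot x_l)^2$ is even. On $H_{1/2}$ we get $2mw\in\Gamma$ and $m|w|^2\equiv v/4\pmod 2$, and this set is empty if $v$ is odd. Choose an odd integer $\iota$ with $\iota^2+1=dm$, $d\in\Z$. Multiplication by $\iota$ permutes each $H_\epsilon$, and $e(\iota w)=\exp(\pi\ii dm|w|^2)\overline{e(w)}$. Therefore
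\begin{equation}\label{phases}
T_0\in\R,\qquad T_{1/2}^2=\ii^{dv/2}|T_{1/2}|^2\quad\text{for even }v.
\end{equation}

Translation by $bx$ preserves $w\cdot x$ modulo $1$ and multiplies $e(w)$ by $(-1)^{ab}\exp(2\pi\ii\, b\,w\cdot x)$. So only the classes for which this factor is $1$ contribute to $T$. Each of them is uniquely $tx+w_1$ with $0\le t<b$ and $w_1\in H_\epsilon$, where $\epsilon=0$ if $ab$ is even and $\epsilon=\frac12$ otherwise. Thus
\[
T=T_\epsilon\sum_{t=0}^{b-1}\exp\bigl(\pi\ii t^2(a+2\epsilon b)/b\bigr).
\]
The last factor is a classical quadratic Gauss sum. Its square is $\ii^{b-1}b$ for odd $b$ and $\ii^ab$ for even $b$. With \eqref{phases} this proves the first two cases.

If $ab$ is odd, then $T_{1/2}\ne0$, so $v$ is even. Also $bx\in H_0$, so $mab$ is even, and hence $m$ is even. Then $d$ is an odd divisor of $\iota^2+1$, so $d\equiv1\pmod4$. This proves the third case.
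\end{proof}

\begin{proof}[Proof of Corollary~\ref{families}]
In (i) we have $r=(p-1)/2$, $m=2p$ and $f=3v/4\equiv1\pmod4$, whereas $a/b=3p/2$ and $3p\equiv3\pmod 4$. In (ii) we have $m=q$, and $s=t-q$ has multiplicity $n=t(q+1)\equiv2\pmod 4$, whereas $a$ is even and $b\equiv1\pmod4$. In (iii) we always have $m=10$, and the congruence fails for $(n,a/b)$ equal to
\[
(63,\tfrac{105}{16}),\ (48,\tfrac{32}7),\ (63,\tfrac{45}8),\ (51,\tfrac{17}4),\ (63,\tfrac{21}4),\ (56,\tfrac{80}{19}),\ (55,\tfrac{25}8).\qedhere
\]
\end{proof}

\begin{remark}
The hypothesis on $r-s$ cannot be dropped, as the $3\times3$ and $4\times4$ rook's graphs show.
\end{remark}

\section{Reduction to unimodular lattices}\label{sect-red}

From now on $G$ has one of the parameter sets of Theorem~\ref{main}, and we refer to each set by its value of $v$. Thus $m=r+3\ge8$ and $k+3=\mu+3(r+1)$.

\subsection{Euclidean representation}
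The matrix $A+3I$ is the Gram matrix of $v$ vectors of norm $3$, which we identify with the vertices. They generate a lattice $L$ in a space $W$ of dimension $f+1$. The vector $h=\frac1{k+3}\sum_{u\in V}u$ satisfies $h\cdot u=1$ and $|h|^2=v/(k+3)=(k-r)/\mu$. For $w\in W$ put $j=j(w)=w\cdot h$. From $(A+3I)^2=m(A+3I)+\mu J$ we get
\begin{equation}\label{frame}
\sum_{u\in V}(w\cdot u)u=mw+\mu jh,
\end{equation}
and therefore
\[
\sum_uw\cdot u=(k+3)j,\quad \sum_u(w\cdot u)^2=m|w|^2+\mu j^2,\quad \sum_{\tilde u\sim u}w\cdot\tilde u=r\,w\cdot u+\mu j.
\]
For $w\in L^*$ the number $\nu=\nu(w)=\sum_u\binom{w\cdot u}2$ is a non-negative integer, and
\begin{equation}\label{nu}
m|w|^2=(k+3)j-\mu j^2+2\nu,\qquad \nu(-w)=\nu(w)+(k+3)j.
\end{equation}
Call $w$ \emph{regular} if $u\mapsto w\cdot u$ is the indicator function of a non-empty set $P$. Then $\nu=0$, $|P|=(k+3)j$, and $P$ induces a subgraph of valency $r+\mu j$.

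\begin{lemma}\label{short}
Let $0\ne w\in L^*$ and $j\ge0$.
\begin{itemize}
\item[(a)] If $j<2/3$, then either $\nu\ge r+1-\mu j$, or $w$ is regular and $j\ge1/3$.
\item[(b)] Let $w$ be regular and $j<2/3$. If $j=1/3$, then $|P|\le f+1$. If $|P|=r+\mu j+3$, then $2|P|\le3(f-1)$.
\item[(c)] If $j=0$ and $|w|^2\le2$, then $4m\le3(f+1)$. If moreover $|w|^2<2$, then $2m-4\le f+1$.
\item[(d)] If $|w|^2\le2<|h|^2$ and $\mu>18$, then $j<2/3$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) If $w\cdot u=-t<0$, the negative values of $w$ on $u$ and its neighbors contribute at least $t+rt-\mu j$ to $\nu$. If there is no negative value and $t$ is the largest value, then $(k+3)j\ge t+rt+\mu j$. That is, $t\le3j<2$.

For (b) and (c), let $C$ be a symmetric matrix with zero diagonal and exactly $D\le2$ non-zero entries, equal to $\pm1$, in each row. Then $2I+C$ is positive semidefinite, and it is non-singular for $D\le1$. For $D=2$ each cycle of $C$ lowers the rank by at most one, so the rank is at least two thirds of the order.

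(b) If $j=1/3$, then $P$ is a clique, so it is linearly independent. In the second case $P$ has Gram matrix $2I+C+J$ with $D=2$ and $(2I+C)J=0$. So the differences of its elements span a space of dimension at least $2|P|/3$. This space is orthogonal to the independent vectors $w$ and $h$.

(c) If $|w\cdot u|\ge2$ for some $u$, then as in (a) the positive values and the negative values each have sum at least $2(r+1)$ in absolute value. This gives $m|w|^2\ge4(r+1)>2m$. So the values are $0,\pm1$, and each of $\pm1$ is taken $\nu$ times, where $m-2\le\nu\le m$. The Gram matrix of these $2\nu$ vertices is $2I+C+(J\oplus J)$ with $D=\nu-m+2$. Its rank is at least that of $2I+C$ and at most $f+1$.

(d) We have $j\le\sqrt2|h|$, and the concave function $(k+3)j-\mu j^2$ exceeds $2m$ at $j=2/3$ and at $j=\sqrt2|h|$.
\end{proof}

\subsection{The embedding}
Let $b$ be the denominator of $|h|^2$. For $v\ne162$ the table gives a lattice $K_0$ of determinant $b$ and the norm of a vector $y\in K_0^*$ generating $K_0^*/K_0$. For $v=225$, the lattice $K_{11}$ is the orthogonal complement of $\omega=(1,1,1,2,2)$ in $\Z^5$, and $y$ is the projection of $(1,0,0,1,1)$.
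\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|ccccccccccc}
v&69&99&105&154&162&196&225&232&261&288&300\\\hline
m&8&12&13&18&18&21&24&22&24&28&30\\
f&23&21&20&21&23&24&24&28&29&27&26\\
|h|^2&3&\frac{11}5&\frac{21}{11}&\frac{11}6&\frac94&\frac73&\frac{25}{11}&\frac{29}{10}&3&\frac83&\frac52\\
K_0&0&\lat5&\lat{11}&\lat6&0&A_2&K_{11}&\lat{10}&0&\lat3&\lat2\\
|y|^2&0&\frac45&\frac1{11}&\frac16&&\frac23&\frac8{11}&\frac1{10}&0&\frac13&\frac12
\end{array}
\]
Put $\hh=h+y$ and $\hL=(L\oplus K_0)+\Z\hh$. This is an integral lattice containing $bh$. For $v=162$ put $\hL=L+\Z\,2h$ instead.

\begin{lemma}\label{embed}
There is an odd unimodular lattice $\Lambda\supset\hL$ such that $K=\Lambda\cap W^\perp$ equals $K_0\oplus K_1$, where $K_1=\Lambda\cap\hL^\perp$. Either of the following can be arranged.
\begin{itemize}
\item[(i)] $K_1$ has rank at most $3$ and no vector of norm $1$.
\item[(ii)] The discriminant form of $K_1$ is anisotropic and its order involves only primes dividing $m$. Moreover, $K_1$ may be replaced by any lattice with the same form.
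\end{itemize}
\end{lemma}

\begin{proof}
An integral lattice embeds in a unimodular lattice of rank larger by at most $3$, see \cite{CS1}. Splitting off the unit vectors of $K_1$ gives (i).

For $v\ne162$, every element of $\hL^*$ is congruent modulo $\hL$ to some $w\in L^*$ with $j\in\Z$. Since $b\mid\mu$, \eqref{frame} gives $m\hL^*\subset\hL$. The same inclusion holds for $v=162$, where $2j\in\Z$. A maximal integral overlattice of $\hL$ has anisotropic discriminant form, and gluing it to a lattice with the opposite form gives (ii).

Finally, let $x\in K$. Then $x\cdot y=x\cdot\hh\in\Z$, so the component of $x$ along $K_0$ lies in $K_0$. Hence $K=K_0\oplus K_1$.
\end{proof}

An anisotropic form has $2$-part of order at most $2$. For odd $p$, its $p$-part is one of the four anisotropic spaces over $\mathbb F_p$. So if $m$ involves only the primes $2$ and $3$, we may take $K_1$ from the list
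\[
\cK=\{0,\ \lat2,\ \lat3,\ \lat6,\ A_2,\ \lat2\oplus\lat3,\ \lat3^2,\ \lat2\oplus\lat3^2\}.
\]

We write $n$ for the rank of $\Lambda$, and $x'$ and $\kappa$ for the projections of $x$ to $W$ and to $K_1\otimes\R$. If $x'\in L^*$, then $j$ and $\nu$ refer to $x'$. A shadow vector $\sigma$ has $\sigma\cdot u\in\frac12+\Z$ for all $u\in V$. So $h/2-\sigma'\in L^*$ and
\begin{equation}\label{shnorm}
m|\sigma'|^2+\mu(\sigma\cdot h)^2=v/4+2\nu(h/2-\sigma').
\end{equation}
By the Cauchy--Schwarz inequality, $|\sigma|^2\ge|h|^2/4>1/4$. Thus Proposition~\ref{moments} applies once we know that $\Lambda$ has no vector of norm $1$.

\section{The case of $v=105$ or $154$}\label{s105}

Here $\hh$ is a root, $K_0=\Z e$ and $y=e/b$. For $v=154$ take $K_1\in\cK$, so that $23\le n\le26$. For $v=105$ take $K_1=0$, $\lat{13}$, $[2,1,7]$ or $\lat{13}\oplus[2,1,7]$, so that $n=22,23,24$ or $25$.

For $x$ with $x'\in L^*$ put $X=x\cdot\hh$ and $a=bj$. If $v=105$, then $a$ is an integer, since $\mu j=2a$ and $(k+3)j=5a$ are. The component of $x$ along $e$ has norm $b(X-j)^2$, so \eqref{nu} gives
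\begin{equation}\label{e105}
\begin{aligned}
13(|x|^2-|\kappa|^2)&=a^2+5a-26aX+143X^2+2\nu&&(v=105),\\
18(|x|^2-|\kappa|^2)&=2a^2+14a-36aX+108X^2+2\nu&&(v=154).
\end{aligned}
\end{equation}
If $X=1$, the right sides are at least $33$ and $95/2$, so $|x|^2>5/2$. If $X=0$ and $x'\ne0$, then Lemma~\ref{short}(a), applied to $\pm x'$, bounds them from below by
\begin{equation}\label{e105b}
\min(a^2+|a|+22,\,36)\quad\text{and}\quad\min(2a^2+2|a|+32,\,36).
\end{equation}
Hence $\Lambda$ has no vector of norm $1$, and all roots other than $\pm\hh$ are orthogonal to $\hh$.

We claim that every $\sigma\in S$ of norm at most $(n-16)/4$ is orthogonal to $\hh$ and has norm greater than $2$. Up to sign, $\sigma\cdot\hh\in\{0,1,2\}$. Put $x=\hh/2-\sigma$. If $\sigma\cdot\hh=0$, then $X=1$ and $|\sigma|^2=|x|^2-\frac12>2$. If $\sigma\cdot\hh=2$, then $\sigma-\hh$ contradicts the previous sentence. It remains to exclude $\sigma\cdot\hh=1$, where $X=0$ and $|x|^2=|\sigma|^2-\frac12\le(n-18)/4$.

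For $v=154$ we have $a=-x\cdot e\in\frac12+\Z$, so $18(|x|^2-|\kappa|^2)\ge67/2$. This forces $n=26$. But then $K_1\supset\lat3^2$ gives $18|\kappa|^2\ge3$, which contradicts $|x|^2\le2$.

For $v=105$ and $x'\ne0$, \eqref{e105b} forces $a=0$ and $|x'|^2<2$, contrary to Lemma~\ref{short}(c). So $x'=0$, and $2x$ is a characteristic vector of $K_1$ of norm $n-18$. None of the four lattices has such a vector. The claim follows.

Now $S_0$ is empty, and \eqref{shadow} with $Q=X^2$ gives $c=8$. Hence $n\le24$. For $n=23,24$ the set $S_1$ is non-empty by \eqref{shadow}, and its vectors have norm at most $2$, contrary to the claim. For $n=22$ we have $v=105$ and $K_1=0$. Take any $\sigma\in S$ orthogonal to $\hh$. Then $x=\hh/2-\sigma$ has $X=1$ and even norm, while the right side of \eqref{e105} is odd. \qed

\section{The case of $v=99$ or $162$}\label{s99}

In both cases we take $K_1\in\cK$.

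\subsection{The case $v=99$}
Here $K_0=\Z e$, $y=2e/5$ and $23\le n\le26$. Put $X=x\cdot\hh$ and $Y=x\cdot(\hh-e)$. The quadratic forms $Y^2$ and $XY$ have traces $4$ and $1$. For $x'\in L^*$ and $a=5j=3X+2Y$, \eqref{nu} gives
\[
12(|x|^2-|\kappa|^2)=9a-6aX+15X^2+2\nu.
\]
Denote this number by $F$. For integer $a$, Lemma~\ref{short}(a) and \eqref{nu} give the following.
\begin{itemize}
\item Let $X=0$. If $a=0$, then $x'=0$ or $F\ge20$. If $|a|=2$, then $F=18$ or $F\ge26$. If $|a|=1$, then $F\ge23$, and if $|a|\ge3$, then $F\ge27$.
\item Let $X=1$. If $a=0$, then $x'=0$ or $F\ge35$. If $a=1$, then $F\ge32$. If $a<0$, then $F\ge44$. Always $F\ge15+3a$.
\end{itemize}
For $x\in\Lambda$ we have $a\equiv X\pmod 2$. So there is no vector of norm $1$. There is also no root $x$ with $X=2$, because $\hh-x$ would have norm $1$. Up to sign, each root outside $K_1$ has
\begin{equation}\label{r99}
(X,Y,|\kappa|^2)=(1,0,0)\ \text{ or }\ (0,1,\tfrac12),\quad\text{or}\quad X=Y=0,\ |\kappa|^2\le\tfrac13.
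\end{equation}

For $\sigma\in S$, the vector $x=\hh/2-\sigma$ has $a\not\equiv X\pmod2$. If $X(\sigma)=\frac12$, then $X(x)=1$, $a=4-2Y(\sigma)$, and $12(|\sigma|^2-|\kappa|^2)=F-3$ is even. Hence $12|\kappa|^2\equiv n\pmod2$, which fails for $K_1=0,\lat3,A_2,\lat3^2$. So $K_1=\lat6$ or $K_1=\lat2\oplus\lat3^{n-24}$.

Since $|\sigma|^2\ge11/20$ on $S$, the set $S_0$ is empty. Let $\sigma\in S_1$ with $X(\sigma)>0$. If $X(\sigma)=5/2$, then $\sigma-\hh$ is too short. If $X(\sigma)=3/2$, then $X(x)=0$, $a$ is odd and $F\le21$, which is impossible. So $X(\sigma)=1/2$ and $F\le33$. Here $F=33$ would require $n=26$ and $\kappa=0$, which is excluded by the summand $\lat3$. Thus either $Y(\sigma)\in\{0,1\}$, or $Y(\sigma)=2$ and $x'=0$. In the last case $\sigma=(\hh-e)/2+\kappa$ with $|\kappa|^2=(n-20)/4$. The number of possible $\kappa$ is $0$ for $n=24$, and at most $4$ for $n=25,26$.

Let $\beta$ be a root of $K_1$, or $\beta=0$ if $K_1=\lat6$, and put
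\[
Q(x)=(x\cdot\beta)^2-Y^2+2XY.
\]
This form has trace $|\beta|^2-2$. It vanishes on all the roots \eqref{r99}, since $|\kappa|^2=\frac12$ is possible only for $\kappa=\pm\beta/2$. For $X(\sigma)=\frac12$ we have $Q(\sigma)\ge-Y(Y-1)$. So $\sum_{S_1}Q\ge0$ for $n=24$, and $\sum_{S_1}Q\ge-16$ for $n=25,26$. But by \eqref{shadow} this sum is $-2c<0$ if $\beta=0$, and $-2^{n-20}$ otherwise. \qed

\subsection{The case $v=162$}
Now $K=K_1$, and $j\in\frac12\Z$ on $\Lambda$. By Lemma~\ref{short}, there is no vector of norm $1$, and a root outside $K$ has either $j=0$ and $|\kappa|^2\le2/9$, or $|j|=1/2$ and $|\kappa|^2=1/3$.

As $2h$ has norm $9$, we have $\sigma\cdot h\in\frac14+\frac12\Z$ on $S$. So \eqref{shnorm} shows that $18|\sigma'|^2$ is an odd integer, that is, $18|\kappa|^2\equiv9n/2+1\pmod2$. In the list $\cK$ this holds only for $\lat3$, with $n=25$, and for $A_2$, with $n=26$. In particular $S_0$ is empty.

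Let $\sigma\in S_1$ with $\sigma\cdot h>0$, and $w=h/2-\sigma'$. If $\sigma\cdot h\ge5/4$, then $|\sigma'|^2=\frac9{16}+|j(w)|+|w|^2$, which exceeds $5/2$ by Lemma~\ref{short}(a),(d). So by \eqref{shnorm} and Lemma~\ref{short}(a), one of the following holds:
\begin{itemize}
\item $\sigma\cdot h=1/4$ and $18|\sigma'|^2\ge39$;
\item $\sigma\cdot h=3/4$, and $18|\sigma'|^2$ is $27$ or at least $41$.
\end{itemize}

For $K=\lat3$ the first case gives $|\kappa|^2=1/12$ and the second gives $|\kappa|^2=3/4$. So $Q=3|\kappa|^2-4(x\cdot h)^2$ vanishes on $S_1$ and on $R$. Its trace is $-6$, which contradicts \eqref{shadow}.

For $K=A_2$ the non-zero norms of $K^*$ are $2/3,2,\dots$. So $\kappa=0$ on $S_1$ and on all roots outside $K$. Then \eqref{shadow} with $Q=|\kappa|^2$ gives $c=12$, whereas $c\ge15$. \qed

\section{The case of $196\le v\le300$}\label{s196}

\subsection{Choice of the lattice}
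Let $d$ be the rank of $K_1$. For $v=232,261,288,300$ we use Lemma~\ref{embed}(i), so that $n-d=30,30,29,28$, respectively. For $v=225$ we take $K_1\in\cK$, and $n=29+d$.

For $v=196$ we have $n=27+d$. We take $K_1$ to be the sum of one of $0,\lat3,\lat3^2,A_2$ and one of $0,B,\lat7^2,\lat7$, where $B=(1,1,1,2)^\perp\subset\Z^4$. In each of these two lists, the norm of a characteristic vector minus the rank is $0,2,4,6$ modulo $8$, in this order. The vector $h-2y$ of norm $5$ is characteristic in $\hL$, and $\hL\oplus K_1$ has odd index in $\Lambda$. Characteristic vectors of $\Lambda$ have norm $n$ modulo $8$, so the two residues add up to $6$. Thus
\[
K_1=A_2,\quad\lat7,\quad\lat3\oplus\lat7^2\quad\text{or}\quad\lat3^2\oplus B.
\]
The first two of these, and $K_1=0$ for $v=225$, are called \emph{exceptional}. They are treated in Section~\ref{exc}.

\subsection{Short vectors}
Let $0\ne w\in L^*$ with $|w|^2\le2$ and $j\ge0$. By Lemma~\ref{short}, $0<j<2/3$, and either $w$ is regular with $j\ge1/3$ and $|w|^2>1$, or
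\[
m|w|^2\ge2m-4+j(k+3-2\mu-\mu j)>3m/2.
\]
If $bj\in\Z$, this and Lemma~\ref{short}(b) leave only the following possibilities:
\begin{equation}\label{list}
\begin{array}{ll}
v=196,261,288:&\text{none};\\[2pt]
v=225:&(j,|w|^2)=(\frac1{11},\frac{257}{132}),\ (\frac5{11},\frac{35}{22}),\ (\frac6{11},\frac{81}{44});\\[2pt]
v=232:&j=\frac1{10},\ |w|^2\ge\frac{219}{110},\quad\text{or}\quad\frac25\le j\le\frac35;\\[2pt]
v=300:&(j,|w|^2)=(\frac12,\frac{17}{10}).
\end{array}
\end{equation}

\begin{lemma}\label{RS}
In the non-exceptional cases, every vector of $\Lambda$ of norm at most $2$ lies in $K$. If $\sigma\in S_0$ and $\sigma\cdot h>|h|/2$, then $\sigma'=h/2$, and $b$ is odd.
\end{lemma}

\begin{proof}
Let $x\in\Lambda\setminus K$ have norm at most $2$. Then $x'$ or $-x'$ appears in \eqref{list}. For $v=232,300$ the component of $x$ along $K_0$ has norm at least $b\operatorname{dist}(j,\Z)^2$, which makes $|x|^2>2$. For $v=225$ the norms of $K_0^*$ and $K_1^*$ lie in $\frac1{11}\Z$ and $\frac16\Z$. This forces $|x'|^2=35/22$ and $|\kappa|^2\in\frac12+\Z$, and again $|x|^2>2$.

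Now put $w=h/2-\sigma'$. Then $j<(|h|^2-|h|)/2$ and $|\sigma|^2=|w|^2+\psi$, where $\psi\ge|h|^2/4-j>0$. Since $bh\in\Lambda$, we have $bj\in\Z$ for odd $b$ and $bj\in\frac12+\Z$ for even $b$. It suffices to show that $w\ne0$ is impossible.

For $v=196,288$ we have $|\sigma|^2\le2$. For $v=261$ we have $|\sigma|^2\le9/4$ and $j\le0$. In these cases $|w|^2<2$, contrary to \eqref{list}. For $v=225$ we have $j\le4/11$, so \eqref{list} gives $j\le1/11$. Then $|w|^2\le67/44$, contrary to \eqref{list}. For $v=300$ we have $j\le1/4$ and $|w|^2\le11/8$. So $w$ or $-w$ is regular with $1/3\le|j|<2/3$, contrary to $j\in\frac14+\frac12\Z$.

For $v=232$ we have $\sigma\cdot y\equiv j+\frac1{20}\pmod1$, so
\[
\psi\ge\tfrac{29}{40}-j+10\operatorname{dist}(j+\tfrac1{20},\Z)^2.
\]
This is at least $3/4$, and it exceeds $5/4$ if $|j|\ge1/3$. As $|\sigma|^2\le9/4$, we get $|w|^2\le3/2$. So $w$ or $-w$ is regular, $|j|\ge1/3$ and $|w|^2>1$. Hence $|\sigma|^2>9/4$, a contradiction.
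\end{proof}

\subsection{The non-exceptional cases}
Let $\chi$ be the number of $\sigma\in S_0$ with $\sigma'=h/2$. Apply \eqref{norm3} to $Q=(x\cdot h)^2/|h|^2$, and keep on the left only the vectors $\pm u$ and $\pm\hh$. By Lemma~\ref{RS},
\begin{equation}\label{ineq}
2(k+3)+2|h|^2\le\gamma(n)+2N+2^{34-n}(|h|^2-1)\chi,
\end{equation}
where $N$ is the number of roots of $K$. For $n=28,\dots,33$ the values of $\gamma(n)$ are $240,192,152,120,96,80$.

A vector counted by $\chi$ has $2\sigma=h+z_0+z_1$, where $z_0\in y+K_0$, the vector $z_1$ is characteristic in $K_1$, and $|h+z_0|^2+|z_1|^2=n-24$. We bound $\chi$ in each case.

For $v=232,300$ we have $\chi=0$ by Lemma~\ref{RS}. For $v=196$ we have $|h+z_0|^2\ge3$, and $|z_1|^2\ge17$ for $n=30$, $|z_1|^2\ge6$ for $n=32$. So $\chi=0$.

For $v=225$ the vector $z_0$ is the projection of some $o\in\Z^5$ with odd entries. Since $|h+z_0|^2$ is an integer, $o\cdot\omega\equiv\pm5\pmod{22}$, and we may assume $o\cdot\omega=\pm5$. Then $|h+z_0|^2=|o|^2\equiv5\pmod8$, so $|z_1|^2=d$. No non-zero lattice in $\cK$ has such a characteristic vector. So $\chi=0$.

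For $v=261,288$ the vector $z_0$ must be $y$. The vectors $z_1$ have a common norm between $2$ and $6$ and are congruent modulo $2K_1$, so their mutual angles exceed $60^\circ$. For $d=0,1,2,3$, both $\chi$ and the number of roots of $K_1$ are therefore at most $0,2,6,12$.

These bounds contradict \eqref{ineq} in every case:
\[
\begin{array}{l|cccccc}
v&196&225&232&261&288&300\\\hline
\text{left side at least}&172&202&165&180&221&245\\
\text{right side at most}&164&172&152&156&212&244
\end{array}
\]

\subsection{The exceptional cases}\label{exc}
Here $K$ is $A_2^2$, $A_2\oplus\lat7$ or $K_{11}$. These have the same discriminant forms as $\lat3^2$, $[5,2,5]$ and $[2,1,6]$, respectively. Gluing $\Lambda\cap W$ to the latter lattice instead, we obtain a new pair $(\Lambda,K)$ with $n=27$.

Let $e_1,e_2$ be the given basis of the new $K$. The class glued to $h$ has order $b$ and norm $-|h|^2$ modulo $1$. So, up to the signs of the $e_i$ in $\lat3^2$ and an overall sign, it contains the following vector $y$:
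\[
y=e/3,\ e=e_1-e_2\quad(v=196);\qquad y=2e/11,\ e=2e_2-e_1\quad(v=225).
\]
Then $\hh=h+y\in\Lambda$ has norm $3$, and $|x|^2\equiv x\cdot\hh\pmod2$ on $L$ and on $K$. By Lemma~\ref{rank27}(a) we may assume that $\hh$ is characteristic. This does not change $K$, whose discriminant form is anisotropic. By \eqref{list}, all vectors of norm at most $2$ lie in $K$; for $v=225$ note that $|x'|^2\in\frac1{11}\Z$ on $\Lambda$. So $N=0$ for $v=196$ and $N=2$ for $v=225$.

Let $z$ be a point which is not a vertex. Then $z\cdot u\in\{0,\pm1\}$, so $\nu$ is the number of vertices with $z\cdot u=-1$. By \eqref{points}, $\sum_{p\in\cP}(p\cdot z)(p\cdot z-1)\le42+2N$, and the term $p=z$ equals $6$. So at most $18+N$ points $p$ have $p\cdot z=-1$. They form pairs $\{p,\hh-z-p\}$ with mutual product $-1$, and each pair contains at most one vertex. Since a vertex has $\nu=3$, every point satisfies
\[
\nu\le9+N/2.
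\]
For a point $z$ put $E=z\cdot e\in\Z$.

Let $v=196$. Then $j=1-E/3$, and \eqref{nu} gives $2\nu\le6+10E-E^2/2$. So $E\ge0$. If $E\ge2$ and $z'\ne0$, then $j\le1/3$, and Lemma~\ref{short}(a),(b) and \eqref{nu} give $\nu\ge10$, which is too large. At most two points lie in $K$, and they have $E=3$. Thus $\sum_\cP E(E-1)\le12$. But \eqref{points} gives $\sum_\cP E(E-1)=756-546=210$.

Let $v=225$, and put $t=z\cdot e_1\in\{0,\pm1\}$. Then $E\equiv t\pmod 2$, and \eqref{nu} gives $\nu=3+3E-6t^2$. As $0\le\nu\le10$, we have $E\in\{0,2\}$ for $t=0$ and $E\in\{1,3\}$ otherwise. So $E(E-2)\le3t^2$. But \eqref{points} gives $\sum_\cP E(E-2)=2900-2200=700$ and $\sum_\cP t^2=100$. \qed

\begin{remark}\label{r189}
For $(189,60,27,15)$ we have $m=18$, $f=28$ and $|h|^2=3$. Lemma~\ref{short}(c) does not exclude roots in $W$. Even without such roots, \eqref{ineq} is an equality for $K=A_2$. We have not been able to decide this case.
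\end{remark}

\section{The case of $(69,20,7,5)$}\label{s69}

Here $\hh=h$, and $K=0$ or $K=\lat2$. Let $0\ne w\in L^*$ have $j\in\Z$. By Lemma~\ref{short}(a), and by the proof of Lemma~\ref{short}(d) with $1$ in place of $2/3$,
\begin{equation}\label{min69}
|w|^2\ge3/2\quad\text{if }j=0,\qquad |w|^2>2\quad\text{if }j\ne0.
\end{equation}
So there are no vectors of norm $1$, and all roots are orthogonal to $h$.

\subsection{The case $K=0$}
Now $n=24$. Each $\sigma\in S_1$ has $\sigma\cdot h=\pm1/2$, since $\sigma\cdot h=3/2$ would give $|\sigma-h/2|^2=5/4$. So \eqref{shadow} with $Q=(x\cdot h)^2$ reads $(48+N)/4=12+3N/4$. Hence $N=0$, $|S_1|=48$ and $\sum_{S_1}(\sigma\cdot x)^2=4|x|^2$.

Taking $x\in S_1$ shows that $S_1=\{\pm\sigma_1,\dots,\pm\sigma_{24}\}$ with mutually orthogonal $\sigma_i$. We choose the signs so that $\sigma_i\cdot h=1/2$. By \eqref{shnorm}, $\sigma_i\cdot u=\pm1/2$ for all vertices $u$. The $69$ sets $B_u=\{i:\sigma_i\cdot u=-1/2\}$ have size $8$, any two of them meet in $2$ or $4$ elements, and each $i$ lies in $23$ of them.

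These sets lie in a doubly even self-dual binary code of length $24$. A word $T$ of weight $4$ in this code would give $\frac12\sum_{i\in T}\sigma_i\in L^*$ with norm $2$ and $j=1$, contrary to \eqref{min69}. So the code is the Golay code. But Brouwer and Calderbank \cite{BC} proved that no $69$ pairwise intersecting octads of the Golay code form a $1$-design.

\subsection{The case $K=\lat2$: the root system}
Apply Lemma~\ref{rank27}(a) to $\Lambda\oplus\Z^2$. We obtain a lattice of rank $27$, now called $\Lambda$, in which $h$ is characteristic. It contains $L$ and three mutually orthogonal roots $\beta_1,\beta_2,\beta_3\in W^\perp$. By \eqref{min69} it has no vector of norm $1$, so $|\alpha\cdot z|\le1$ for every root $\alpha$ and every point $z$.

By \eqref{nu}, a point has $\nu=3-2\sum_i(z\cdot\beta_i)^2$. Together with \eqref{min69}, this shows:
\begin{equation}\label{two}
\text{a point or a root is non-orthogonal to at most one }\beta_i.
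\end{equation}
Let $R_0$ be the set of roots in $W$. Let $\cW_i$ and $\cZ_i$ be the sets of roots and of points having product $1$ with $\beta_i$. The involution $\alpha\mapsto\beta_i-\alpha$ shows that $|\cW_i|$ is even. For a vertex $u$, let $\rho(u)$ and $b_i(u)$ count the elements of $R_0$ and of $\cW_i$ having product $1$ with $u$. Let $a_i(u)$ count the $z\in\cZ_i$ with $z\cdot u=-1$.

Exactly $b_i(u)$ elements of $\cZ_i$ have product $2$ with $u$. The elements of $\cW_i$ have $\nu=6$ and those of $\cZ_i$ have $\nu=1$. Hence
\begin{equation}\label{sums}
\sum_ub_i(u)=6|\cW_i|,\qquad\sum_u\bigl(a_i(u)+b_i(u)\bigr)=|\cZ_i|.
\end{equation}

Project the vectors of $\Lambda$ with $x\cdot\beta_2\equiv x\cdot\beta_3\pmod2$ to $\{\beta_2,\beta_3\}^\perp$. The image $\Lambda^{(1)}$ is unimodular of rank $25$, because adjoining $(\beta_2\pm\beta_3)/2$ to these vectors gives the unimodular lattice $\Lambda^{(1)}\oplus\Z^2$. It has no vector of norm $1$. Its shadow consists of $h/2$ plus the projections of the remaining vectors of $\Lambda$. By \eqref{two}, the roots of $\Lambda^{(1)}$ are $\pm\beta_1$, $\pm\cW_1$ and $R_0$, and its set $S_1$ consists of
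\[
\pm(h/2+\alpha'),\ \alpha\in\cW_2\cup\cW_3,\qquad\text{and}\qquad\pm(h/2-z'),\ z\in\cZ_2\cup\cZ_3.
\]

We apply \eqref{shadow} to $\Lambda^{(1)}$ and to its two analogues. The form $(x\cdot\beta_1)^2$ gives $c=8+2|\cW_1|$, that is, $|R_0|=6|\cW_1|-6$. So all $\cW_i$ have the same size $\ell\ge2$. The formula for $|S_1|$ gives $|\cZ_2|+|\cZ_3|=96+6\ell$, so $|\cZ_i|=48+3\ell$. The form $(x\cdot u)^2$ gives $a_2+a_3=2\ell-2\rho-4b_1-2b_2-2b_3$. Solving the three equations of this kind, we find
\begin{equation}\label{a1}
a_1=\ell-\rho-2b_2-2b_3,
\end{equation}
and symmetrically for $a_2$ and $a_3$.

The numbers $b_1(u)$ and $b_2(u)$ cannot both be positive. Indeed, the corresponding roots $\alpha_1,\alpha_2$ would be orthogonal by \eqref{two}, and then the point $u-\alpha_1-\alpha_2$ would violate \eqref{two}. Since $a_1-a_2=2b_1-2b_2$, it follows that $a_1\ge2b_1$. By \eqref{sums}, $48-3\ell\ge12\ell$. So $\ell=2$ and $|R_0|=6$, and each $\beta_i$ lies in a component of type $A_2$ orthogonal to $R_0$.

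We claim that $\cZ_i\perp R_0$. Suppose that $z\in\cZ_1$, $\alpha\in R_0$ and $z\cdot\alpha=\pm1$, and change the sign of $\alpha$ so that $z\cdot\alpha=1$. There is a vertex $u$ with $z\cdot u\in\{2,-1\}$. In the first case $z-u\in\cW_1$ and $b_1(u)>0$. The formula for $a_2$ gives $\rho(u)=0$, so $z\cdot\alpha=0$, a contradiction. In the second case $\tilde z=h-u-z+\beta_1$ is another point counted by $a_1(u)$, and $z\cdot\tilde z=0$. By \eqref{a1}, $a_1(u)=2$ and $\rho(u)=0$. Then $z-\alpha$ is also counted by $a_1(u)$, although $z\cdot(z-\alpha)=2$. This proves the claim.

Now \eqref{shadow} for $\Lambda^{(1)}$ and the form $(x\cdot\alpha)^2$, $\alpha\in R_0$, gives $\sum_{\tilde\alpha\in R_0}(\tilde\alpha\cdot\alpha)^2=12$. Hence $R_0$ has type $A_2$, and $\Lambda$ has root system $A_2^4$.

\subsection{The case $K=\lat2$: the contradiction}
Write $R_0=\{\varepsilon_i-\varepsilon_l\}$, where $|\varepsilon_i|^2=2/3$ and $\varepsilon_1+\varepsilon_2+\varepsilon_3=0$. The projection of a point to the span of $R_0$, its \emph{weight}, is $0$ or $\pm\varepsilon_i$. By the claim and the action of the Weyl group, a point of non-zero weight is orthogonal to the other three components. So it equals $h/3\pm\varepsilon_i+t$, where $t$ has norm $2$ and lies in the $18$-dimensional space orthogonal to $h$ and to all roots. The set $D_\pm$ of vectors $t$ that occur does not depend on $i$. By \eqref{points} with $x\in R_0$, we have $|D_+|+|D_-|=54$.

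Distinct elements of $D_+$ have product $0$ or $-1$. Indeed, product $1$ would give a new root, and product $-2$ a point of weight $-2\varepsilon_i$. If $t_1\cdot t_2=t_2\cdot t_3=-1$ and $t_1\cdot t_3=0$, then $t_1+t_2+t_3$ is a new root. So $D_+$ splits into mutually orthogonal classes of size at most $3$, with product $-1$ inside each class. A class of size $1,2,3$ spans $1,2,2$ dimensions. The same holds for $D_-$. Hence each of $D_+$ and $D_-$ consists of nine mutually orthogonal triples, each with sum zero.

Every root in $R_0$ has product $1$ with exactly $8$ vertices. So there are $p$ vertices of each weight $\varepsilon_i$ and $q$ of each weight $-\varepsilon_i$, where $p+q=8$. We may assume $p\le4$. Let $P_i$ and $Q_i$ be the sums of the vectors $t$ over the vertices of weight $\varepsilon_i$ and $-\varepsilon_i$.

Products of distinct vertices are $0$ or $1$. It follows that vertices of weights $\varepsilon_i\ne\varepsilon_l$ use different triples, and likewise for $-\varepsilon_i\ne-\varepsilon_l$. Vertices of weights $\varepsilon_i$ and $-\varepsilon_i$ have $t\cdot\tilde t=1/3$, because the other possible value $4/3$ would give a new root $t-\tilde t-\varepsilon_l$. Thus the $P_i$ are mutually orthogonal, so are the $Q_i$, and $P_i\cdot Q_i=pq/3$.

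By \eqref{frame} applied to $R_0$, the vector $\delta=P_i-Q_i$ does not depend on $i$. So $|P_i|^2+|P_l|^2=|Q_i|^2+|Q_l|^2$ for $i\ne l$, and it follows that all six norms are equal, say to $2g$. Here $g$ is the number of triples that are used, but not completely, by any one weight. Therefore
\[
g\le\min(3,p),\qquad|\delta|^2=4g-2pq/3.
\]
Subtracting the sum of the vertices of weight $-\varepsilon_1$ from the sum of those of weight $\varepsilon_1$ shows that $\delta-\varepsilon_1+jh/3\in\Lambda$ whenever $j\equiv p-q\pmod3$.

If $p=0$, then $g=0$, so $3$ divides $q=8$. If $p=1$, then $|\delta|^2<0$. If $p=2$, then $\delta=0$ and $\varepsilon_1+h/3$ is a lattice vector of norm $1$. If $p=4$, then $|\delta|^2=4/3$ and $\delta-\varepsilon_1$ is a new root. All of these are impossible.

So $p=3$. Then $g=3$, $|\delta|^2=2$, and $\delta\in D_-$. The five vertices of each weight $-\varepsilon_i$ are distributed over three triples as $2+2+1$. The single vector $t$ satisfies $t\cdot\delta=t\cdot P_i-t\cdot Q_i=1-2=-1$. So $\delta$ is non-orthogonal to three different triples of $D_-$. This contradiction completes the proof of Theorem~\ref{main}. \qed

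\begin{thebibliography}{LWYC}

\bibitem[Ak]{Ak} K. Akiyama, \emph{Nonexistence of a strongly regular graph with parameters $(266,45,0,9)$: a certificate-free Lean proof}, arXiv:2609.08319.

\bibitem[AM]{AM} J. Azarija and T. Marc, \emph{There is no $(75,32,10,16)$ strongly regular graph}, Linear Algebra Appl. 557 (2018), 62--83.

\bibitem[BMV]{BMV} E. Bannai, A. Munemasa and B. Venkov, \emph{The nonexistence of certain tight spherical designs}, St. Petersburg Math. J. 16 (2005).

\bibitem[BPR]{BPR} A. V. Bondarenko, A. Prymak and D. Radchenko, \emph{Non-existence of $(76,30,8,14)$ strongly regular graph}, arXiv:1410.6748.

\bibitem[Bo]{Bo} R. E. Borcherds, \emph{The Leech lattice and other lattices}, Ph.D. thesis, Cambridge.

\bibitem[Br]{Br} A. E. Brouwer, \emph{Parameters of strongly regular graphs}, \url{https://aeb.win.tue.nl/graphs/srg/srgtab.html}.

\bibitem[BC]{BC} A. E. Brouwer and A. R. Calderbank, \emph{An Erd\H os--Ko--Rado theorem for regular intersecting families of octads}, Graphs Combin. 2 (1986), 309--316.

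\bibitem[BvM]{BvM} A. E. Brouwer and H. Van Maldeghem, \emph{Strongly regular graphs}, Cambridge University Press, 2022.

\bibitem[Ca]{Ca} A. R. Calderbank, \emph{The application of invariant theory to the existence of quasi-symmetric designs}, J. Combin. Theory Ser. A 44 (1987).

\bibitem[CS1]{CS1} J. H. Conway and N. J. A. Sloane, \emph{Low-dimensional lattices V: integral coordinates for integral lattices}, Proc. Roy. Soc. London Ser. A 426 (1989).

\bibitem[CS2]{CS2} J. H. Conway and N. J. A. Sloane, \emph{A note on optimal unimodular lattices}, J.~Number Theory 72 (1998), 357--362.

\bibitem[Eq]{Eq} \emph{Equiangular lines in dimension $19$ and the lattice of a Seidel matrix}, preprint, arXiv:2612.07140.

\bibitem[KG]{KG} J. H. Koolen and B. Gebremichel, \emph{There does not exist a strongly regular graph with parameters $(1911,270,105,27)$}, Electron. J. Combin. 29 (2022).

\bibitem[LWYC]{LWYC} Z.-Q. Liao, J. Wang, W.-H. Yu and J. Cai, \emph{Nonexistence of strongly regular graphs via Gegenbauer positivity and SRG counting}, arXiv:2610.20259.

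\bibitem[LY]{LY} Z.-Q. Liao and W.-H. Yu, \emph{Nonexistence of strongly regular graphs via multipoint spherical semidefinite bounds}, arXiv:2609.37901.

\bibitem[MH]{MH} J. Milnor and D. Husemoller, \emph{Symmetric bilinear forms}, Springer, 1973.

\bibitem[NV]{NV} G. Nebe and B. Venkov, \emph{On tight spherical designs}, St. Petersburg Math. J. 24 (2013).

\bibitem[Pa]{Pa} C. Pache, \emph{Shells of selfdual lattices viewed as spherical designs}, Internat. J. Algebra Comput. 15 (2005).

\bibitem[SZ]{SZ} S. Shpectorov and T. Zhao, \emph{Strongly regular graphs with parameters $(85,14,3,2)$ do not exist}, preprint, 2025.

\end{thebibliography}

\end{document}
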